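\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathscr U}
\newcommand{\curE}{\mathscr E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\Nu}{Nu}
\DeclareMathOperator{\Ra}{Ra}

\begin{document}
\title[Sharp bounds on the heat transfer rate]{Sharp bounds on the heat transfer rate via passive advection in the plane}
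\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A uniformly heated fluid is stirred by a steady incompressible flow and cooled at the boundary. How small can the temperature be made if the $L^p$ norm of the velocity is at most $\U$? We show that in a periodic strip, and in every smooth bounded planar domain, the least possible $L^q$ norm of the temperature is comparable to $\min\{p,\ln\U\}/\U$, uniformly in $p,q\in[1,\infty]$. This closes the gaps in a theorem of Iyer and Van, and shows that the rate $1/\U$ found by Marcotte, Doering, Thiffeault and Young is optimal. We also find the optimal rate under every $W^{1,p}$ constraint. For $p=2$ it contains a logarithm, and the same argument proves Kumar's conjecture that the logarithm in the wall-to-wall transport bound of Doering and Tobasco is sharp for steady planar flows. The lower bounds use test functions that depend on the stream function, and the upper bounds use exact solutions with prescribed isotherms.
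\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

Stirring helps a warm fluid give up its heat to a cold wall. It also has a cost, and the designer of a heat exchanger would like to know how much cooling a given amount of stirring can buy.

In the simplest model the fluid fills a region $\Omega$ and moves with a prescribed steady velocity $v$ satisfying
\begin{equation}\label{e:incomp}
\nabla\cdot v=0\quad\text{in }\Omega\,,\qquad v\cdot\hat n=0\quad\text{on }\partial\Omega\,.
\end{equation}
One part of the boundary, $\partial_D\Omega$, is kept cold, and the rest, $\partial_N\Omega$, is insulated. Under uniform heating the steady temperature $T=T^v$ solves
\begin{equation}\label{e:T}
-\Delta T+v\cdot\nabla T=1\ \text{ in }\Omega\,,\qquad T=0\ \text{ on }\partial_D\Omega\,,\qquad \partial_{\hat n}T=0\ \text{ on }\partial_N\Omega\,.
\end{equation}
For $k\in\{0,1\}$ and $p,q\in[1,\infty]$ the quantity of interest is
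\begin{equation*}
\cE^{k,p}_q(\U)=\inf\bigl\{\norm{T^v}_{L^q}\;:\; v\in L^\infty(\Omega)\text{ satisfies \eqref{e:incomp} and }\norm{v}_{W^{k,p}}\le\U\bigr\}\,.
\end{equation*}
Here $\U$ is the P\'eclet number. The condition $v\in L^\infty$ is qualitative: it makes \eqref{e:T} well posed, and it enters none of our constants. The lower bounds below therefore pass to solutions with rougher velocities that are obtained by approximation.

The case $k=0$, $p=2$, $q=1$ was introduced by Marcotte, Doering, Thiffeault and Young~\cite{MDTY}. Using matched asymptotics they found convection rolls in the disk whose total heat is of order $1/\U$, and they asked for a lower bound of the same order. Iyer and Van~\cite{IV} studied general exponents in a periodic strip with one cold wall and one insulated wall. (Their diffusivity is $1/2$, which only affects constants.) They proved that for all $q$ and all $\mu>0$,
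\begin{equation}\label{e:IV}
\cE^{0,\infty}_q(\U)\ge\frac1{C\U}\,,\qquad
\cE^{0,p}_q(\U)\le
\begin{cases}
C\,\U^{-1}\ln\U & p<2\,,\\
C_\mu\,\U^{-\frac{2p}{3p-2}+\mu}\ln\U & p\ge2\,.
\end{cases}
\end{equation}
They had no lower bound for $p<\infty$, and they expected the logarithm to be necessary when $q=\infty$. They also reported that forthcoming work of Doering and Tobasco gives the upper bound $C(p,q)/\U$ when $p,q<\infty$. For the disk, Tobasco~\cite{Tob} proved $1/(C\U^2)\le\cE^{0,2}_1(\U)\le C/\U$. Recently Bl\"oss Braga and Fantuzzi~\cite{BF} raised this lower bound to $(\ln\U)^2/(C\U^2)$ in disks and annuli. To our knowledge this is the best lower bound known under an energy constraint.

Our main result gives the order of $\cE^{0,p}_q$ for all exponents. Unless stated otherwise, $\Omega$ is either a periodic strip $(\R/P\Z)\times(0,1)$ or a bounded domain in $\R^2$ with smooth boundary, and $\partial_D\Omega$ is a nonempty union of components of $\partial\Omega$.

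\begin{theorem}\label{t:energy}
There is a constant $C=C(\Omega)$ such that for all $p,q\in[1,\infty]$ and all $\U\ge C$,
\begin{equation}\label{e:main}
\frac{\min\{p,\ln\U\}}{C\,\U}\le\cE^{0,p}_q(\U)\le\frac{C\min\{p,\ln\U\}}{\U}\,.
\end{equation}
\end{theorem}

For each $p<\infty$ the optimal rate is thus $1/\U$. This answers the question in~\cite{MDTY}, and shows that the logarithm in \eqref{e:IV} can be removed even when $q=\infty$. For $p=\infty$ the optimal rate is $\ln\U/\U$, so neither bound in \eqref{e:IV} is sharp there, and a logarithm is unavoidable even when $q=1$.

Here is a heuristic explanation, in the spirit of the branching flows in~\cite{Busse,TD,DT,Tob} and of the discussion in~\cite{Kumar}. Rolls of speed $V$ can carry heat across a layer of thickness $y$ only if their width is at least $\sqrt{y/V}$, since otherwise diffusion equalizes neighboring streams. In a steady planar flow, however, a wide roll can hand its heat to narrower ones only by diffusion, and this requires its width to be at most $\sqrt{y/V}$. Each dyadic layer along the wall therefore has a thermal resistance of order $1/V$, and the total resistance is about $\int dy/(yV(y))$. If $p<\infty$, the speed may grow towards the wall and make this integral converge. If $p=\infty$, it may not.

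The lower bound of order $1/\U$ does not depend on the dimension, and needs only the $L^1$ norm of the velocity.

\begin{proposition}\label{p:L1}
Let $\Omega$ be a periodic strip or a smooth bounded domain in $\R^d$, $d\ge2$. There is a constant $C=C(\Omega)$ such that every bounded $v$ satisfying \eqref{e:incomp} obeys
\begin{equation*}
\norm{T^v}_{L^1}\ge\frac{1}{C(1+\norm{v}_{L^1})}\,.
\end{equation*}
\end{proposition}

We turn next to constraints on the velocity gradient. Iyer and Van proved $\cE^{1,p}_q(\curE)\le C(\ln\curE)^{13}\curE^{-2/5}$ and $\cE^{1,\infty}_q(\curE)\ge1/(C\curE)$. In the disk, Tobasco~\cite{Tob} placed $\cE^{1,2}_1(\curE)$ between constant multiples of $\curE^{-2/3}$ and $(\ln\curE)^{4/3}\curE^{-2/3}$, and conjectured that the second rate is the true one. Writing $A\asymp B$ for $B/C\le A\le CB$, we have the following.

\begin{theorem}\label{t:enstrophy}
For all $p,q\in[1,\infty]$ and all sufficiently large $\curE$,
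\begin{equation*}
\cE^{1,p}_q(\curE)\asymp
\begin{cases}
\curE^{-2/3} & 1\le p<2\,,\\
(\ln\curE)^{4/3}\,\curE^{-2/3} & p=2\,,\\
\curE^{-p/(2p-1)} & 2<p\le\infty\,,
\end{cases}
\end{equation*}
with constants depending only on $\Omega$ and $p$. For $p=\infty$ the last rate is $\curE^{-1/2}$.
\end{theorem}

In both theorems the upper bounds are attained by smooth flows that vanish near $\partial\Omega$. The results are therefore the same under no-slip conditions.

The proof for $p=2$ also applies to transport between a hot and a cold wall. In a periodic strip let $\theta$ solve $-\Delta\theta+v\cdot\nabla\theta=0$, with $\theta=0$ on one wall and $\theta=1$ on the other. The Nusselt number is $\Nu(v)=\abs{\Omega}^{-1}\int_\Omega\abs{\nabla\theta}^2$.

\begin{corollary}\label{c:wall}
There is a constant $C=C(P)$ such that if $\curE\ge C$, and $v$ is bounded and satisfies \eqref{e:incomp} and $\norm{\nabla v}_{L^2}\le\curE$, then
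\begin{equation*}
\Nu(v)\le\frac{C\,\curE^{2/3}}{(\ln\curE)^{4/3}}\,.
\end{equation*}
\end{corollary}

Doering and Tobasco~\cite{TD,DT} constructed steady planar no-slip flows that reach this rate, and proved the upper bound $C\curE^{2/3}$. Kumar~\cite{Kumar} showed that $\curE^{2/3}$ is attained in three dimensions, and conjectured that the rate in Corollary~\ref{c:wall} is optimal for steady flows in two. The corollary proves the strong form of his conjecture.

Two questions remain open. We do not prove that the ratios in Theorems~\ref{t:energy} and~\ref{t:enstrophy} converge, as the conjectures in~\cite{Tob} also predict. Moreover,~\cite{Tob} allows time dependent flows. Proposition~\ref{p:L1} extends to these (Remark~\ref{r:time}), but our logarithmic lower bounds are proved only for steady flows.

\subsection*{Plan of the paper}
Section~\ref{s:lower} contains the proofs of Proposition~\ref{p:L1} and of the lower bound in Theorem~\ref{t:energy}. The lower bounds in Theorem~\ref{t:enstrophy}, and Corollary~\ref{c:wall}, are proved in Section~\ref{s:enstrophy}. In Section~\ref{s:upper} we derive all the upper bounds from one family of flows (Proposition~\ref{p:flows}). These flows are built for the strip and the disk in Section~\ref{s:model}, and are carried over to other domains in Section~\ref{s:domains}.

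\section{Lower bounds}\label{s:lower}

By H\"older's inequality it is enough to prove lower bounds for $q=1$ and upper bounds for $q=\infty$. The letter $C$ denotes a constant that depends only on $\Omega$, except in the proof of Theorem~\ref{t:enstrophy}, where it may also depend on $p$.

Let $H^1_D$ be the space of $H^1(\Omega)$ functions that vanish on $\partial_D\Omega$. Condition \eqref{e:incomp} means that $\int_\Omega v\cdot\nabla f=0$ for all $f\in W^{1,1}(\Omega)$, and $T=T^v$ is the unique element of $H^1_D$ with
\begin{equation}\label{e:weak}
\int_\Omega\bigl(\nabla T\cdot\nabla\xi+\xi\,v\cdot\nabla T\bigr)=\int_\Omega\xi\qquad\text{for all }\xi\in H^1_D\,.
\end{equation}
Testing with the negative part of $T$, and then with $T$, gives
\begin{equation}\label{e:energy}
T\ge0\,,\qquad\norm{\nabla T}_{L^2}^2=\norm{T}_{L^1}\,.
\end{equation}
We call a nonnegative $W\in H^1(\Omega)$ a \emph{supersolution} if it satisfies \eqref{e:weak} with ``$\ge$'' for all nonnegative $\xi\in H^1_D$. Testing with $(T-W)_+$ shows that $T\le W$ for every supersolution $W$.

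We begin with Proposition~\ref{p:L1}. As in Moser's proof of the Harnack inequality~\cite{Moser}, we test the equation against a negative power of the solution.

\begin{proof}[Proof of Proposition~\ref{p:L1}]
Fix $\phi\in C_c^\infty(\Omega)$ with $\int\phi^2=1$, and let $\tau=\norm{\phi}_{L^\infty}^2\norm{T}_{L^1}>0$. Take $\xi=\phi^2(T+\tau)^{-2}$ in \eqref{e:weak}. Since $(T+\tau)^{-2}\nabla T=-\nabla(T+\tau)^{-1}$, we get
\begin{align*}
\int_\Omega\frac{\phi^2}{(T+\tau)^2}
&=\int_\Omega\Bigl(-\frac{2\phi^2\abs{\nabla T}^2}{(T+\tau)^3}+\frac{2\phi\nabla\phi\cdot\nabla T}{(T+\tau)^2}+\frac{v\cdot\nabla\phi^2}{T+\tau}\Bigr)\\
&\le\int_\Omega\frac{\frac12\abs{\nabla\phi}^2+\abs{v}\abs{\nabla\phi^2}}{T+\tau}\le\frac{C(1+\norm{v}_{L^1})}{\tau}\,.
\end{align*}
By Jensen's inequality the left side is at least $(\tau+\int\phi^2T)^{-2}\ge1/(4\tau^2)$. Hence $1/\tau\le C(1+\norm{v}_{L^1})$.
\end{proof}

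\begin{remark}\label{r:time}
Suppose $v$ depends on time and $T\ge0$ solves $\partial_tT-\Delta T+v\cdot\nabla T=1$. For constant $\tau$ the same test function produces one more term, the time derivative of the bounded quantity $-\int\phi^2/(T+\tau)$. Averaging in time and applying Jensen's inequality in space and time, we see that Proposition~\ref{p:L1} holds with both norms replaced by their long time averages.
\end{remark}

The remaining lower bounds come from test functions that rise from $0$ to a constant value near the boundary, and change as little as possible along streamlines.

Fix $y_0>0$ so small that the $2y_0$-neighborhoods of the components of $\partial\Omega$ are disjoint and carry smooth coordinates $(x,y)$, where $y$ is the distance to the boundary and $x\in\T$ is arclength along it. Here $\T$ is a circle of the appropriate length. We call $\cC=\T\times(0,y_0)$ a \emph{collar}, and take derivatives and norms on $\cC$ with respect to the flat coordinates $(x,y)$. By \eqref{e:incomp}, on each collar $v$ has a Lipschitz stream function $\psi$ with $\psi(x,0)=0$ and
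\begin{equation*}
v\cdot\nabla f\,dA=\{\psi,f\}\,dx\,dy\,,\qquad\text{where}\quad\{\psi,f\}=\psi_xf_y-\psi_yf_x
\end{equation*}
and $dA$ is the area element of $\Omega$. Also $\norm{\nabla\psi}_{W^{k,p}(\cC)}\le C\norm{v}_{W^{k,p}(\Omega)}$ for $k=0,1$. For $f\in L^2(\cC)$ put
\begin{equation*}
\norm{f}_*=\sup\Bigl\{\int_\cC\theta f\;:\;\theta\in H^1(\cC),\ \theta(\cdot,0)=0,\ \norm{\nabla\theta}_{L^2}\le1\Bigr\}\,.
\end{equation*}
A \emph{barrier of height $M$} is a Lipschitz function $\xi\ge0$ on $\cC$ with $\xi(\cdot,0)=0$ and $\xi(\cdot,y_0)=M$. Its \emph{cost} is
\begin{equation*}
Q(\xi)=\norm{\nabla\xi}_{L^2}^2+\norm{\{\psi,\xi\}}_*^2\,.
\end{equation*}
The next lemma is a form of the dual variational principle of~\cite{DT,Tob}.

\begin{lemma}\label{l:barrier}
If every collar has a barrier of height $M$ and cost at most $Q$, then $\norm{T^v}_{L^1}\ge M^2/(CQ)$.
\end{lemma}

\begin{proof}
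The function $T^v$ is a supersolution for the problem in which the whole boundary is cold, so we may assume $\partial_D\Omega=\partial\Omega$. Let $\xi$ equal the given barrier on each collar, and $M$ elsewhere. By \eqref{e:weak} and \eqref{e:energy},
\begin{equation*}
\frac MC\le\int_\Omega\xi=\int_\Omega\bigl(\nabla T\cdot\nabla\xi-T\,v\cdot\nabla\xi\bigr)\le C\sqrt Q\,\norm{\nabla T}_{L^2}=C\sqrt{Q\norm{T}_{L^1}}\,.\qedhere
\end{equation*}
\end{proof}

Functions of $\psi$ are classical test functions for cellular flows~\cite{FP}. Our barrier is, up to cutoffs, the logarithm of $y+\psi^2/V$. Given $V>0$ and $0<h\le y_0/8$, choose $\varphi\in C_c^\infty((h,y_0))$ with
\begin{equation*}
0\le\varphi(z)\le\frac1z\,,\qquad\abs{\varphi'(z)}\le\frac{C}{z^2}\,,\qquad\varphi(z)=\frac1z\ \text{ for }2h\le z\le\frac{y_0}2\,.
\end{equation*}
Let $\Phi(z)=\int_0^z\varphi$ and $M=\Phi(y_0)$, so that $M\asymp\ln(y_0/h)$. Define
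\begin{equation}\label{e:xi0}
z=y+\frac{\psi^2}{V}\,,\qquad\xi_0=\Phi(z)\,,\qquad G(y,t)=\int_0^t\varphi\Bigl(y+\frac{r^2}V\Bigr)\,dr\,.
\end{equation}
Then $\xi_0$ is a barrier of height $M$. We write $G_y$ for the derivative of $G$ in its first argument.

\begin{lemma}\label{l:cost}
For all $t\in\R$ we have
\begin{equation}\label{e:G}
\abs{G(y,t)}+(y+h)\abs{G_y(y,t)}\le C\sqrt{\frac{V}{y+h}}\,.
\end{equation}
Moreover, for every $\eta\in[0,y_0)$,
\begin{equation}\label{e:cost}
\int_{\{y>\eta\}}\abs{\nabla\xi_0}^2+\norm{\one_{\{y>\eta\}}\{\psi,\xi_0\}}_*^2
\le C\Bigl(\frac1h+VM+\frac1V\int_{\{y>\eta\}}\varphi(z)\abs{\nabla\psi}^2\Bigr)\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $\varphi$ vanishes below $h$, we have $\varphi(z)\le2/(z+h)$ and $\abs{\varphi'(z)}\le C/(z+h)^2$. Integrating these bounds over $r\in(0,\infty)$ gives \eqref{e:G}. In particular $\norm{G(y,\psi)}_{L^2}^2\le CVM$. In the bracket the terms containing $\psi_y$ cancel, and
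\begin{equation*}
\{\psi,\xi_0\}=\varphi(z)\psi_x=\partial_x\bigl[G(y,\psi)\bigr]\,.
\end{equation*}
An integration by parts in $x$ bounds the second term on the left of \eqref{e:cost} by $CVM$. For the first term we use $\varphi(z)\psi^2\le V$ to get
\begin{equation*}
\abs{\nabla\xi_0}^2\le2\varphi(z)^2+\frac{8\varphi(z)^2\psi^2\abs{\nabla\psi}^2}{V^2}\le\frac{8}{(y+h)^2}+\frac8V\varphi(z)\abs{\nabla\psi}^2\,,
\end{equation*}
and integrate.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:energy}]
For $p<2$ the bound follows from Proposition~\ref{p:L1}, so let $p\ge2$ and $\norm{v}_{L^p}\le\U$. Put $\Lambda=\min\{p,\ln\U\}$, and use $\xi_0$ with $V=\U$ and $h=y_0e^{-\Lambda}/8$. Then
\begin{equation*}
M\asymp\Lambda\,,\qquad h^{-1}\le C\U\,,\qquad h^{-2/p}\le C\,.
\end{equation*}
By H\"older's inequality and interpolation,
\begin{equation*}
\int_\cC\varphi(z)\abs{\nabla\psi}^2\le C\U^2\,\Bigl\|\frac1{y+h}\Bigr\|_{L^1}^{1-2/p}\,\Bigl\|\frac1{y+h}\Bigr\|_{L^\infty}^{2/p}\le C\U^2\Lambda\,.
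\end{equation*}
Hence $Q(\xi_0)\le C\U\Lambda$ by \eqref{e:cost}, and Lemma~\ref{l:barrier} gives $\norm{T^v}_{L^1}\ge\Lambda/(C\U)$.
\end{proof}

\section{Lower bounds for enstrophy constrained flows (Theorem~\ref{t:enstrophy})}\label{s:enstrophy}

When second derivatives of $\psi$ are controlled, the last integral in \eqref{e:cost} can be integrated by parts. This is all that is needed for $p<2$. The critical case $p=2$ takes more work, and rests on the following statement.

\begin{proposition}\label{p:critical}
Let $V$ be sufficiently large. Suppose $\psi$ is Lipschitz on $\cC$, $\psi(\cdot,0)=0$, and $\norm{\nabla^2\psi}_{L^2(\cC)}^2\le V^3\ln V$. Then there is a barrier of cost at most $CV\ln V$, whose height $M\asymp\ln V$ depends only on $V$ and $y_0$.
\end{proposition}

We first deduce the results of the introduction from it.

\begin{proof}[Proof of the lower bounds in Theorem~\ref{t:enstrophy}]
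Let $\norm{v}_{W^{1,p}}\le\curE$. In each case we find a barrier and apply Lemma~\ref{l:barrier}.

If $p<2$, use $\xi_0$ with $h=y_0/8$, so that $M\asymp1$. The function $G(y,\psi)$ vanishes at $y=0$ and $y=y_0$, and its gradient is $\varphi(z)\nabla\psi+(0,G_y)$. By \eqref{e:G},
\begin{equation*}
\int_\cC\varphi(z)\abs{\nabla\psi}^2=-\int_\cC\bigl(G\,\Delta\psi+G_y\psi_y\bigr)\le C\sqrt V\,\curE\,.
\end{equation*}
With $V=\curE^{2/3}$, \eqref{e:cost} gives $Q(\xi_0)\le C\curE^{2/3}$.

If $p=2$, apply Proposition~\ref{p:critical} with $V^3\ln V=C\curE^2$. Then $V\asymp\curE^{2/3}(\ln\curE)^{-1/3}$, and
\begin{equation}\label{e:ratio}
\frac{M^2}{Q}\ge\frac{\ln V}{CV}\asymp\frac{(\ln\curE)^{4/3}}{\curE^{2/3}}\,.
\end{equation}

If $p>2$, the usual background profile $\xi=\min\{y/h,1\}$ of~\cite{DC} is enough. Here $\{\psi,\xi\}=h^{-1}\psi_x\one_{\{y<h\}}$. Both $\psi_x$ and the test functions defining $\norm{\cdot}_*$ vanish at $y=0$, so the Poincar\'e and H\"older inequalities give
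\begin{equation*}
\norm{\{\psi,\xi\}}_*\le\norm{\psi_x}_{L^2(\{y<h\})}\le h\norm{\psi_{xy}}_{L^2(\{y<h\})}\le Ch^{3/2-1/p}\curE\,.
\end{equation*}
With $h=\curE^{-p/(2p-1)}$ we find $Q(\xi)\le C(h^{-1}+h^{3-2/p}\curE^2)\le C/h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:wall}]
In the strip $\abs{\nabla^2\psi}=\abs{\nabla v}$. Apply Proposition~\ref{p:critical}, with $V^3\ln V=\curE^2$, on the collar of the wall where $\theta=0$. Extend the barrier $\xi$ by $M$ to the rest of the strip. Then $\xi-M\theta\in H^1_0(\Omega)$, and testing the equation for $\theta$ with this function gives
\begin{equation*}
M\norm{\nabla\theta}_{L^2}^2=\int_\Omega\bigl(\nabla\theta\cdot\nabla\xi-\theta\,v\cdot\nabla\xi\bigr)\le C\sqrt{Q(\xi)}\,\norm{\nabla\theta}_{L^2}\,.
\end{equation*}
So $\Nu(v)\le CQ(\xi)/M^2$, and \eqref{e:ratio} finishes the proof.
\end{proof}

The difficulty in Proposition~\ref{p:critical} is that the fluid may slip along the wall. Where it slips fast, $\xi_0$ rises too steeply. We therefore keep $\xi_0$ only above a thin layer, and replace it inside the layer by a function that rises at a rate adapted to the slip velocity. For the rest of this section $V$ is large,
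\begin{equation}\label{e:params}
E^2=V^3\ln V\,,\qquad h=V^{-1/20}\,,\qquad\eta=V^{-19/20}\,,
\end{equation}
and $\psi$ is as in Proposition~\ref{p:critical}. We define $\xi_0$ by \eqref{e:xi0}, so that $M\asymp\ln V$.

\begin{lemma}\label{l:outer}
We have $\int_{\{y>\eta\}}\varphi(z)\abs{\nabla\psi}^2\le CV^2\ln V$.
\end{lemma}

\begin{lemma}\label{l:inner}
There is a Lipschitz function $\xi_1\ge0$ on $\T\times[0,\eta]$ with $\xi_1(\cdot,0)=0$, $\xi_1(\cdot,\eta)=\xi_0(\cdot,\eta)$, and
\begin{equation*}
\int_{\{y<\eta\}}\abs{\nabla\xi_1}^2+\norm{\one_{\{y<\eta\}}\{\psi,\xi_1\}}_*^2\le CV\,.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:critical}]
Let $\xi=\xi_1$ for $y\le\eta$ and $\xi=\xi_0$ for $y\ge\eta$. This is a barrier of height $M$. By \eqref{e:cost} and Lemmas~\ref{l:outer} and~\ref{l:inner}, its cost is at most $CV\ln V$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:outer}}
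We remove the slip from $\nabla\psi$ by setting $X=(X_1,X_2)=(\psi_x,\ \psi_y-\psi/y)$. Since $\psi(\cdot,0)=0$,
\begin{equation*}
X_2=\frac1y\int_0^yr\,\psi_{yy}(x,r)\,dr\,,\qquad\nabla\cdot X=\Delta\psi-\frac{X_2}{y}\,.
\end{equation*}
Hardy's inequality gives $\norm{X_2/y}_{L^2}+\norm{\nabla\cdot X}_{L^2}\le CE$.

Choose a smooth $\omega(y)\in[0,1]$ with $\omega=0$ for $y\le\eta/2$, $\omega=1$ for $y\ge\eta$, and $\abs{y\omega'}\le C$. The function $\omega(y)G(y,\psi)$ vanishes at both ends of the collar, and its gradient is $\omega\varphi(z)\nabla\psi+(0,\omega'G+\omega G_y)$. Integrating by parts and using \eqref{e:G},
\begin{equation*}
\int_\cC\omega\varphi(z)\,\nabla\psi\cdot X=-\int_\cC\omega G\,\nabla\cdot X-\int_\cC y(\omega'G+\omega G_y)\frac{X_2}{y}\le C\sqrt{VM}\,E\,.
\end{equation*}
Now $2\nabla\psi\cdot X\ge\abs{\nabla\psi}^2-\psi^2/y^2$, and $\varphi(z)\psi^2\le V$. Therefore
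\begin{equation*}
\int_\cC\omega\varphi(z)\abs{\nabla\psi}^2\le C\sqrt{VM}\,E+V\int_\cC\frac{\omega}{y^2}\le C\sqrt{VM}\,E+\frac{CV}{\eta}\,.
\end{equation*}
By \eqref{e:params} the right side is at most $CV^2\ln V$.\qed

\subsection{Proof of Lemma~\ref{l:inner}}
Let $a=\sqrt{Vh/2}$. Since $\eta\le h/2$, we have
\begin{equation}\label{e:vanish}
\Phi(\eta+t^2/V)=0\qquad\text{for }\abs{t}\le a\,.
\end{equation}

\step1 We construct a slowly varying minorant $b$ of $\max\{a,\abs{\psi(\cdot,\eta)}\}$. Divide $\T$ into intervals $I_n=[x_n,x_{n+1}]$ of equal length $L\asymp V^{-1/2}$, and note that $\eta\le L\le y_0/3$. On the square $S_n=[x_{n-1},x_{n+2}]\times[0,3L]$ let $u_n$ be the average of $\psi_y$, and put
\begin{equation*}
e_n=\norm{\nabla^2\psi}_{L^2(S_n)}\,,\qquad\psi_n=\psi-u_ny\,.
\end{equation*}
Then $\sum e_n^2\le3E^2$. The function $\partial_y\psi_n$ has mean zero on $S_n$, and $\partial_x\psi_n$ vanishes on the bottom side of $S_n$. By the Sobolev--Poincar\'e inequality,
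\begin{equation}\label{e:L8}
\norm{\nabla\psi_n}_{L^8(S_n)}\le CL^{1/4}e_n\,.
\end{equation}
Since $\psi_n(\cdot,0)=0$, Morrey's inequality gives
\begin{equation}\label{e:morrey}
\abs{\psi(x,\eta)-\eta u_n}\le r_n:=C\eta^{3/4}L^{1/4}e_n\qquad\text{for }x\in[x_{n-1},x_{n+2}]\,.
\end{equation}
Let $b$ be continuous on $\T$ and linear on each $I_n$, with
\begin{equation*}
b(x_n)=\max\Bigl\{a,\ \min_{[x_{n-1},x_{n+1}]}\abs{\psi(\cdot,\eta)}\Bigr\}\,.
\end{equation*}
The minima defining $b(x_n)$ and $b(x_{n+1})$ are taken over intervals that contain $I_n$. By \eqref{e:morrey}, both minima are within $r_n$ of $\eta\abs{u_n}$. So on $I_n$ we have
\begin{equation}\label{e:b}
a\le b\le\max\{a,\abs{\psi(\cdot,\eta)}\}\,,\qquad\eta\abs{u_n}\le b+r_n\,,\qquad\abs{b'}\le\frac{2r_n}{L}\,.
\end{equation}

\step2 Fix a smooth $\zeta\colon\R\to[0,1]$ that vanishes on $[-\frac12,\frac12]$ and equals $1$ outside $(-1,1)$. Define
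\begin{equation*}
F(x,t)=\Phi\Bigl(\eta+\frac{t^2}{V}\Bigr)\,\zeta\Bigl(\frac{t}{b(x)}\Bigr)\,,\qquad\xi_1=F(x,\psi)\,.
\end{equation*}
Clearly $\xi_1(\cdot,0)=0$. At a point $(x,\eta)$ with $\abs\psi\ge b$ we have $\xi_1=\xi_0$. If instead $\abs\psi<b$, then $b=a$ by \eqref{e:b}, and both functions vanish by \eqref{e:vanish}. Next, $\varphi(\eta+t^2/V)\le V/t^2$, and $\abs t\ge b/2$ on the support of $F$. Hence
\begin{equation}\label{e:F}
\abs{F_t}\le\frac{CM}{b}\,,\qquad\abs{F_x}\le\frac{CM\abs{b'}}{b}\one_{\{\abs t\le b\}}\,.
\end{equation}

\step3 We estimate the gradient. On $I_n\times(0,\eta)$, \eqref{e:b}, \eqref{e:F} and $\eta\le L$ give
\begin{equation*}
\abs{\nabla\xi_1}\le CM\,\frac{\abs{u_n}+\abs{\nabla\psi_n}+\abs{b'}}{b}\le CM\Bigl(\frac1\eta+\frac{r_n}{\eta a}+\frac{\abs{\nabla\psi_n}}{a}\Bigr)\,.
\end{equation*}
By \eqref{e:L8}, \eqref{e:morrey} and H\"older's inequality,
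\begin{equation*}
\int_{I_n\times(0,\eta)}\Bigl(\frac{r_n^2}{\eta^2}+\abs{\nabla\psi_n}^2\Bigr)\le C\bigl(L^{3/2}\eta^{1/2}+L^{5/4}\eta^{3/4}\bigr)e_n^2\le CL^{3/2}\eta^{1/2}e_n^2\,.
\end{equation*}
Summing in $n$ and using \eqref{e:params},
\begin{equation*}
\int_{\{y<\eta\}}\abs{\nabla\xi_1}^2\le CM^2\Bigl(\frac1\eta+\frac{L^{3/2}\eta^{1/2}E^2}{a^2}\Bigr)\le CM^2\bigl(V^{19/20}+V^{33/40}\ln V\bigr)\le CV\,.
\end{equation*}

\step4 Finally we estimate the bracket. We have
\begin{equation*}
\{\psi,\xi_1\}=-F_x(x,\psi)\psi_y=\partial_yH\,,\qquad\text{where}\quad H(x,y)=\int_{\psi(x,y)}^{\psi(x,\eta)}F_x(x,t)\,dt\,.
\end{equation*}
Here $H(\cdot,\eta)=0$, and $\abs H\le CM\abs{b'}$ by \eqref{e:F}. The test functions vanish at $y=0$, so integrating by parts in $y$ produces no boundary terms. Thus
\begin{equation*}
\norm{\one_{\{y<\eta\}}\{\psi,\xi_1\}}_*^2\le CM^2\eta\int_\T\abs{b'}^2\le CM^2\eta^{5/2}L^{-1/2}E^2\le CM^2V^{7/8}\ln V\le CV\,.
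\end{equation*}
This completes the proof.\qed

\section{Upper bounds (Theorems~\ref{t:energy} and~\ref{t:enstrophy})}\label{s:upper}

All our upper bounds come from branching flows whose rolls have width $\lambda y^\beta$ at distance $y$ from the wall. The branching stops at the distance $\delta$ where the rolls are as wide as they are tall. Flows of this general shape were used in~\cite{TD,DT,Tob} to bound integral quantities. Our version also controls the maximum of the temperature.

\begin{proposition}\label{p:flows}
There is a constant $C=C(\Omega)$ with the following property. Let $\beta\in[\frac13,\frac34]$, $0<\lambda\le\frac14$ and $\delta=\lambda^{1/(1-\beta)}$. Then there is a smooth, compactly supported, divergence free field $v$ on $\Omega$ such that
\begin{equation}\label{e:Tbound}
\norm{T^v}_{L^\infty}\le C\lambda^2\int_\delta^1t^{2\beta-2}\,dt\,,
\end{equation}
and, for all $p\in[1,\infty]$,
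\begin{equation}\label{e:vbound}
\norm{v}_{L^p}\le\frac{C}{\lambda^2}\norm{t^{1-2\beta}}_{L^p(\delta,1)}\,,\qquad
\norm{v}_{W^{1,p}}\le\frac{C}{\lambda^3}\norm{t^{1-3\beta}}_{L^p(\delta,1)}\,.
\end{equation}
\end{proposition}

The two theorems now follow by choosing $\beta$ and $\lambda$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:energy}]
Take $\beta=\frac12+\frac1{4p}$. Then $\norm{t^{1-2\beta}}_{L^p(0,1)}\le2$, so $\norm{v}_{L^p}\le\U$ for a suitable $\lambda$ with $\lambda^{-2}\asymp\U$. By \eqref{e:Tbound},
\begin{equation*}
\norm{T^v}_{L^\infty}\le\frac C\U\int_\delta^1t^{\frac1{2p}-1}\,dt\le\frac C\U\min\Bigl\{2p,\ \ln\frac1\delta\Bigr\}\,.
\end{equation*}
Since $\delta\ge\lambda^4$, we have $\ln(1/\delta)\le C\ln\U$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{t:enstrophy}]
Let $\beta_p=\frac13+\frac1{3p}$. Proposition~\ref{p:flows} gives the following estimates.
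\begin{itemize}
\item If $p<2$, take $\beta\in(\frac12,\beta_p)$. Then $\norm{v}_{W^{1,p}}\le C\lambda^{-3}$ and $T^v\le C\lambda^2$.
\item If $p=2$, take $\beta=\frac12$. Then $\norm{v}_{W^{1,2}}\le C\lambda^{-3}\abs{\ln\lambda}^{1/2}$ and $T^v\le C\lambda^2\abs{\ln\lambda}$.
\item If $p>2$, take $\beta\in(\beta_p,\frac12)$. Since $\lambda=\delta^{1-\beta}$, we get $\norm{v}_{W^{1,p}}\le C\delta^{-2+1/p}$ and $T^v\le C\delta$.
\end{itemize}
In each case choose $\lambda$ so that the bound on $\norm{v}_{W^{1,p}}$ equals $\curE$.
\end{proof}

To treat the strip and the disk together, let $\T=\R/2\pi\Z$ from now on, and give $\cM=\T\times(0,1)$ the metric $\rho(y)^2dx^2+dy^2$. If $\rho$ is a positive constant, $\cM$ is a periodic strip. If $\rho=1-y$, it is the unit disk without its center. Let $e_1,e_2$ be the unit vectors in the $x$ and $y$ directions. A stream function $\psi$ defines the divergence free field $v=-\psi_ye_1+\rho^{-1}\psi_xe_2$. Put $m(y)=y(1-y)$.

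\begin{lemma}\label{l:model}
Let $\rho$ be a positive constant or $1-y$. Let $R$ be a smooth positive function on $(0,1)$ with
\begin{equation}\label{e:R}
R\le C_0\rho\,,\qquad\abs{R^{(n)}}\le C_nR\,m^{-n}\quad\text{for all }n\ge1\,.
\end{equation}
For $\beta,\lambda,\delta$ as in Proposition~\ref{p:flows}, there are smooth functions $\psi$ and $\Theta$ on $\cM$ with the following properties.
\begin{enumerate}
\item $-\Delta\Theta+v\cdot\nabla\Theta=-R'/\rho$.
\item Where $m<\delta/C$, we have $\psi=0$, and $\Theta$ is a function of $y$ with derivative $R/\rho$.
\item $\Theta$ increases in $y$ from $0$ at $y=0$ to a constant $\Theta^*$ at $y=1$, and $\Theta^*\le C\lambda^2\int_\delta^1t^{2\beta-2}\,dt$.
\item $\abs{v}\le C\lambda^{-2}m^{1-2\beta}$ and $\abs{v}/m+\abs{\nabla v}\le C\lambda^{-3}m^{1-3\beta}$.
\end{enumerate}
The constant $C$ depends only on $\rho$ and $R$.
\end{lemma}

We prove this lemma in the next section.

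\begin{proof}[Proof of Proposition~\ref{p:flows} for the strip and the disk]
In the strip, place a cold wall at $y=0$ and take $R=\rho(1-y)$. In the disk take $R=(1-y)^2/2$. In both cases \eqref{e:R} holds and $-R'/\rho=1$. By (2), in the strip $\partial_y\Theta=0$ at $y=1$, and in the disk $\Theta=\Theta^*-(1-y)^2/4$ is smooth at the center. So $\Theta$ is a supersolution, and (3) gives \eqref{e:Tbound}. By (2) and (4), the estimates \eqref{e:vbound} hold with $(\delta/C,1)$ in place of $(\delta,1)$. This replacement changes the norms by a bounded factor.
\end{proof}

\section{Flows with prescribed isotherms (proof of Lemma~\ref{l:model})}\label{s:model}

Instead of choosing a flow and estimating its temperature, we choose the level curves of the temperature and solve for the flow. Along a level curve of $\Theta$, the equation is an ordinary differential equation for $\psi$. It has a periodic solution exactly when the heat conducted across the curve equals the heat produced behind it, and we arrange this by choosing the value of $\Theta$ on each curve. If the curves are strongly corrugated, a small temperature difference is enough to conduct the required heat.

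\subsection{An exact solution}
Let $Y\colon\T\times[0,1]\to[0,1]$ be smooth, with $Y_s>0$, and with $Y(x,s)=s$ for $s$ near $0$ and $1$. Then $(x,s)\mapsto(x,Y(x,s))$ is a diffeomorphism of $\cM$. We look for a solution of the form
\begin{equation*}
\Theta(x,Y(x,s))=g(s)\,,\qquad\psi(x,Y(x,s))=\Psi(x,s)\,.
\end{equation*}
In the coordinates $(x,y)$ we have
\begin{equation*}
\rho\,\Delta\Theta=\partial_x(\rho^{-1}\Theta_x)+\partial_y(\rho\,\Theta_y)\,,\qquad\rho\,v\cdot\nabla\Theta=\psi_x\Theta_y-\psi_y\Theta_x\,,
\end{equation*}
with $\Theta_x=-g'Y_x/Y_s$ and $\Theta_y=g'/Y_s$. When we pass to the coordinates $(x,s)$, the expression $Y_s(\partial_xA+\partial_yB)$ becomes $\partial_x(Y_sA)+\partial_s(B-Y_xA)$. Writing $\rho=\rho(Y)$, we obtain
\begin{equation*}
\rho Y_s\,\Delta\Theta=-g'\,\partial_x\Bigl(\frac{Y_x}{\rho}\Bigr)+\partial_s(g'K)\,,\qquad\rho Y_s\,v\cdot\nabla\Theta=g'\Psi_x\,,
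\end{equation*}
where
\begin{equation*}
K=\frac{\rho^2+Y_x^2}{\rho Y_s}\,.
\end{equation*}
Property (1) is therefore equivalent to
\begin{equation}\label{e:ode}
g'\,\partial_x\Bigl(\Psi+\frac{Y_x}{\rho}\Bigr)=\partial_sN\,,\qquad\text{where}\quad N=g'K-R(Y)\,.
\end{equation}
Let a bar denote the average in $x$, and let $\partial_x^{-1}$ denote the mean zero antiderivative of a mean zero function. We define
\begin{equation}\label{e:exact}
g(0)=0\,,\qquad g'=\frac{\overline{R(Y)}}{\overline K}\,,\qquad\Psi=-\frac{Y_x}{\rho}+\frac{1}{g'}\,\partial_s\partial_x^{-1}N\,.
\end{equation}
The choice of $g'$ makes $\overline N=0$ for every $s$. So $\Psi$ is well defined and \eqref{e:ode} holds. On any open interval of $s$ where $Y\equiv s$, we have
\begin{equation}\label{e:flat}
K=\rho\,,\qquad g'=R/\rho\,,\qquad N=0\,,\qquad\Psi=0\,.
\end{equation}

\subsection{The choice of isotherms}
For $j\in\Z$ let
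\begin{equation*}
s_j=\frac{2^j}{1+2^j}\,,\qquad m_j=m(s_j)\,,\qquad\ell_j=\lambda m_j^\beta\,,\qquad a_j=\frac{m_j}{\ell_j}=\Bigl(\frac{m_j}{\delta}\Bigr)^{1-\beta}\,.
\end{equation*}
Put $\rho_j=\rho(s_j)$ and $R_j=R(s_j)$. The layer $s_j<s<s_{j+1}$ has thickness comparable to $m_j$. Its rolls will have width comparable to $\ell_j$, and hence aspect ratio comparable to $a_j$. Each of $m_j,\ell_j,a_j,\rho_j,R_j$ changes by a bounded factor when $j$ changes by one.

Let $J=\{j:m_j\ge\delta\}$. This is a finite interval of integers, and it contains $0$ because $\delta\le1/8$. For $j\in J$ we have $\ell_j\le m_j\le C\rho_j$, so we can choose $k_j\in\{1,2,4,\dots\}$ with $k_j\asymp\rho_j/\ell_j$.

Fix $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Define
\begin{equation*}
\chi_j(s)=\chi\Bigl(\log_2\frac{s}{1-s}-j\Bigr)\,,\qquad Y(x,s)=s+c_0\sum_{j\in J}m_j\chi_j(s)\cos(k_jx)\,.
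\end{equation*}
On the layer $s_j<s<s_{j+1}$ only $\chi_j$ and $\chi_{j+1}$ can be nonzero, and at each point one of them equals $1$. Also $\abs{\chi_j^{(n)}}\le C(n)m_j^{-n}$. We fix the absolute constant $c_0>0$ so small that
\begin{equation}\label{e:Y}
\abs{Y_s-1}\le\tfrac12\,,\qquad\abs{Y-s}\le\tfrac12m(s)\,.
\end{equation}
In particular $m(Y)\asymp m(s)$. We define $\Theta$ and $\psi$ by \eqref{e:exact}, so that (1) holds.

Call the $j$th layer \emph{active} if $j\in J$ or $j+1\in J$. On active layers $m\asymp m_j\ge\delta/2$ and $a_j\ge1/2$. Outside the closure of the active layers $Y\equiv s$ and $m\le C\delta$. So \eqref{e:flat} gives (2).

\subsection{Estimates on an active layer}
Fix an active layer. For a function $f(x,s)$ on it and a number $A>0$, write $f\prec A$ if
\begin{equation*}
\abs{\partial_x^i\partial_s^nf}\le C(i,n)\,A\,\Bigl(\frac{\rho_j}{\ell_j}\Bigr)^im_j^{-n}\qquad\text{for all }i,n\ge0\,,
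\end{equation*}
with constants independent of $j$, $\lambda$ and $\beta$. If $f\prec A$ and $\tilde f\prec\tilde A$, then $f\tilde f\prec A\tilde A$ and $\overline f\prec A$. If also $f\ge A/C$, then $1/f\prec1/A$. Since the $k_j$ are powers of two, all the functions below have a common period in $x$ of size at most $C\ell_j/\rho_j$. For such a function with mean zero, $f\prec A$ implies $\partial_x^{-1}f\prec A\ell_j/\rho_j$.

\step1 We estimate $K$. From the definition of $Y$,
\begin{equation*}
Y-s\prec m_j\,,\qquad Y_s\prec1\,,\qquad Y_x\prec\rho_ja_j\,.
\end{equation*}
By \eqref{e:R}, \eqref{e:Y} and the chain rule, $\rho(Y)\prec\rho_j$ and $R(Y)\prec R_j$, and also $\rho(Y)\asymp\rho_j$ and $R(Y)\asymp R_j$. Hence $K\prec\rho_ja_j^2$. We claim that
\begin{equation}\label{e:Klower}
\overline K\ge\rho_ja_j^2/C\,.
\end{equation}
Indeed, $\overline K\ge(\rho_j+\overline{Y_x^2}/\rho_j)/C$. If one of $j,j+1$ is not in $J$, then $a_j\le2$, and the first term suffices. Otherwise we use that $\sin(k_jx)\sin(k_{j+1}x)$ has nonnegative average, which gives
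\begin{equation*}
\overline{Y_x^2}\ge\frac{c_0^2}{2}\bigl(m_j^2k_j^2\chi_j^2+m_{j+1}^2k_{j+1}^2\chi_{j+1}^2\bigr)\ge\frac{\rho_j^2a_j^2}{C}\,.
\end{equation*}

\step2 We estimate the temperature. By \eqref{e:exact} and \eqref{e:Klower},
\begin{equation}\label{e:gprime}
g'\asymp\frac{R_j}{\rho_ja_j^2}\,,\qquad g'\prec\frac{R_j}{\rho_ja_j^2}\,.
\end{equation}
Since $R\le C_0\rho$, this gives $g'\le C\lambda^2m^{2\beta-2}$ on the active layers. The remaining values of $s$ form a set of length at most $C\delta$, on which $g'\le C_0$ by \eqref{e:flat}. As $\delta=\lambda^2\delta^{2\beta-1}$, we conclude that
\begin{equation*}
\Theta^*=g(1)\le C\delta+C\lambda^2\int_{\delta/C}^1t^{2\beta-2}\,dt\le C\lambda^2\int_\delta^1t^{2\beta-2}\,dt\,.
\end{equation*}
Together with $g'>0$, this proves (3).

\step3 We estimate the velocity. By \eqref{e:gprime} we have $N\prec R_j$, and so
\begin{equation*}
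\partial_s\partial_x^{-1}N\prec\frac{R_j\ell_j}{\rho_jm_j}=\frac{R_j}{\rho_ja_j}\,.
\end{equation*}
Both terms in the formula \eqref{e:exact} for $\Psi$ are therefore $\prec a_j$. In the coordinates $(x,s)$, the derivatives along $e_1$ and $e_2$ are
\begin{equation*}
D_1=\frac1\rho\Bigl(\partial_x-\frac{Y_x}{Y_s}\partial_s\Bigr)\,,\qquad D_2=\frac{1}{Y_s}\partial_s\,.
\end{equation*}
If $f\prec A$, then $D_1f\prec A/\ell_j$, and also $D_2f\prec A/\ell_j$ because $\ell_j\le2m_j$. Now $v=-(D_2\Psi)e_1+(D_1\Psi)e_2$ and $\abs{\nabla e_i}\le\abs{\rho'}/\rho\le C/m_j$. Thus
\begin{equation*}
\abs v\le\frac{Ca_j}{\ell_j}=\frac{Cm_j^{1-2\beta}}{\lambda^2}\,,\qquad\frac{\abs v}{m_j}+\abs{\nabla v}\le\frac{Ca_j}{\ell_j^2}=\frac{Cm_j^{1-3\beta}}{\lambda^3}\,.
\end{equation*}
This is (4), and the proof of Lemma~\ref{l:model} is complete.\qed

\section{General planar domains (proof of Proposition~\ref{p:flows})}\label{s:domains}

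We transplant the flows of Lemma~\ref{l:model} by conformal maps, a device used for cooling problems by Alben~\cite{Alben}. We need two classical facts. First, a doubly connected domain whose boundary components are not points is conformally equivalent to a periodic strip of some period. Second, by the Kellogg--Warschawski theorem, the conformal maps from the disk or the strip extend smoothly, with nonvanishing derivative, across the preimages of smooth boundary arcs (see~\cite[Chapter~3]{Pom}).

Let $f$ map $\cM$ conformally into $\Omega$. The functions $\psi\circ f^{-1}$ and $\Theta\circ f^{-1}$ solve the equation in Lemma~\ref{l:model} with the source divided by $\abs{f'}^2$. The new velocity $\tilde v$ satisfies
\begin{equation}\label{e:conf}
\abs{\tilde v}\circ f=\frac{\abs v}{\abs{f'}}\,,\qquad\abs{\nabla\tilde v}\circ f\le\frac{C}{\abs{f'}^2}\Bigl(\abs{\nabla v}+\frac{\abs{f''}}{\abs{f'}}\abs v\Bigr)\,.
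\end{equation}

Let $\Gamma_0\subseteq\partial_D\Omega$ be a component of the boundary, and let $\Gamma_1,\dots,\Gamma_n$ be the others. If $n\le1$, we map the disk or a strip onto $\Omega$, sending $\{y=0\}$ to $\Gamma_0$. Then $\abs{f'}\asymp1$ and $\abs{f''}\le C$. With $\Theta$ as in Section~\ref{s:upper}, a fixed multiple of $\Theta\circ f^{-1}$ is a supersolution, and the proposition follows from \eqref{e:conf}. From now on we assume $n\ge2$, and cut $\Omega$ into annuli.

\step1 For $1\le i\le n$ choose a smooth closed curve $\gamma_i$ close to $\Gamma_i$, so that $\gamma_i$ and $\Gamma_i$ bound an annulus $A_i\subset\Omega$. The closures of these annuli are disjoint. Join $\gamma_i$ to $\gamma_{i+1}$, for $1\le i<n$, by pairwise disjoint smooth arcs outside the annuli. Deform the resulting graph near each vertex so that it consists there of three straight segments meeting at angles $2\pi/3$. Removing the closed annuli and the arcs from $\Omega$ leaves a doubly connected domain $A_0$.

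For $0\le i\le n$ let $f_i\colon\cM_i\to A_i$ be a conformal map from a periodic strip. We arrange that $\{y=0\}$ corresponds to $\Gamma_0$ when $i=0$, and to $\gamma_i$ when $i\ge1$. Near a preimage $w_*$ of a vertex, Schwarz reflection shows that
\begin{equation*}
f_i(w)=f_i(w_*)+(w-w_*)^{2/3}u(w)\,,
\end{equation*}
with $u$ holomorphic and $u(w_*)\ne0$. So if $\varrho$ denotes the distance to the finite set of these preimages, then $\abs{f_i'}\asymp\varrho^{-1/3}$ and $\abs{f_i''}\le C\varrho^{-4/3}$. Since $\varrho\ge m$, it follows that
\begin{equation}\label{e:fi}
\frac1C\le\abs{f_i'}\le Cm^{-1/3}\,,\qquad\frac{\abs{f_i''}}{\abs{f_i'}}\le\frac Cm\,,\qquad\sup_y\int_\T\abs{f_i'}\,dx\le C\,.
\end{equation}

\step2 Apply Lemma~\ref{l:model} on each $\cM_i$, with
\begin{equation*}
\frac{R}{\rho}=1+\int_y^1m^{-2/3}\quad\text{for }i=0\,,\qquad\frac R\rho=\int_y^1m^{-2/3}\quad\text{for }i\ge1\,.
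\end{equation*}
These functions satisfy \eqref{e:R}, and the source is $m^{-2/3}$ in both cases. Call the resulting temperatures $\Theta_i$, and let $v$ equal the transplanted velocity on each $A_i$. This field is smooth, divergence free and compactly supported.

The area element of $A_i$ is $\abs{f_i'}^2$ times that of $\cM_i$. By \eqref{e:fi} we have $\abs{f_i'}^{2-p}\le C^p\abs{f_i'}$ for $1\le p<\infty$, and $\abs{f_i'}^{-2}\le C\abs{f_i'}^{-1}$. Combining these with \eqref{e:conf}, \eqref{e:fi} and properties (2) and (4) gives \eqref{e:vbound} for $p<\infty$, with constants independent of $p$. The case $p=\infty$ follows by letting $p\to\infty$.

\step3 For a constant $B\ge1$ define
\begin{equation*}
W=B\,\Theta_0\circ f_0^{-1}\ \text{ on }A_0\,,\qquad W=B\,\Theta_0^*+\Theta_i\circ f_i^{-1}\ \text{ on }A_i\,,\quad i\ge1\,.
\end{equation*}
Then $W$ is nonnegative, and it is continuous because it tends to $B\Theta_0^*$ on all sides of the graph. By conformal invariance of the Dirichlet integral, $W\in H^1(\Omega)$.

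Let $\xi\ge0$ be smooth on $\overline\Omega$ and vanish on $\Gamma_0$, and put $\xi_i=\xi\circ f_i$. We change variables in each annulus, integrate by parts, and use (1) and (2). With $c_1=\int_0^1m^{-2/3}$ this gives
\begin{align*}
\int_\Omega\bigl(\nabla W\cdot\nabla\xi+\xi\,v\cdot\nabla W\bigr)
\ge{}&\sum_{i=0}^n\int_{\cM_i}m^{-2/3}\xi_i\\
&+B\int_{\{y=1\}}\xi_0-c_1\sum_{i=1}^n\int_{\{y=0\}}\xi_i\,,
\end{align*}
where the last integrals are taken with respect to arclength in the strips. By \eqref{e:fi} we have $m^{-2/3}\ge\abs{f_i'}^2/C$, so the first sum is at least $C^{-1}\int_\Omega\xi$.

The image of $\{y=1\}$ under $f_0$ contains every $\gamma_i$. On $\gamma_i$, the images of arclength under $f_0$ and $f_i$ have densities $1/\abs{f_0'}$ and $1/\abs{f_i'}$. Both are comparable to the square root of the distance to the nearest vertex. So the boundary terms have a nonnegative sum once $B$ is large, depending only on $\Omega$. By density, $CW$ is a supersolution. Hence
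\begin{equation*}
T^v\le CW\le C\sum_{i=0}^n\Theta_i^*\,,
\end{equation*}
and \eqref{e:Tbound} follows from (3).\qed

\end{document}
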